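\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\A{\mathcal A}
\def\F{\mathcal F}
\def\D{\mathcal D}
\def\OO{\mathcal O}
\def\dd{i\partial\bar\partial}
\def\Sym{\operatorname{Sym}}
\def\Im{\operatorname{Im}}
\def\rat{\dashrightarrow}

\begin{document}

\title{Rational maps from locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two superrigidity theorems for dominant rational maps between
coarse moduli spaces. There is no such map $\A_g\rat\A_h$ between
moduli spaces of principally polarized abelian varieties if
$g>h\geq45$. For large $e$, every such map from an irreducible locally
symmetric variety of rank at least two to the moduli space $\F_{2e}$
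of polarized K3 surfaces comes from an inclusion of arithmetic groups.
In particular, $\F_{2d}$ dominates $\F_{2e}$ if and only if $d/e$ is
the square of an integer.
\end{abstract}

\maketitle

\section{Introduction}

Holomorphic maps out of locally symmetric varieties of higher rank are
severely restricted by the superrigidity theorem of Margulis and by
the metric rigidity theorems of Mok and To \cite{mok,to}. These
results concern maps which lift to the symmetric domains. A rational
map between coarse moduli spaces need not lift. It may send a divisor
to infinity or into the branch locus, and then it induces no
homomorphism of arithmetic groups.

Some dominant maps arise naturally. One can forget a level structure,
and inclusions of lattices give the finite maps
$\F_{2em^2}\to\F_{2e}$ between moduli spaces of polarized K3 surfaces
found by O'Grady and Kond\=o \cite{og,ko}. Farb \cite{fa} has proposed
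the general principle that maps between natural moduli spaces,
rational maps included, should all come from such constructions. For
rational maps to $\A_h$ or $\F_{2e}$ two restrictions are unavoidable.
These spaces contain rational curves, so we consider dominant maps.
They are unirational for small $h$ and $e$, so the target must be
large. They are of general type for $h\geq7$ and $e>61$; see
\cite{gr,ghs}.

The closest earlier results that we know go back to Freitag, who used
holomorphic tensors to study subvarieties and birational automorphisms
of $\A_h$. Along these lines Tsuyumine \cite{ts} showed that $\A_h$ has
no nontrivial birational automorphism for $h\geq10$, and Weissauer
\cite{we} treated subvarieties of small codimension. Ma \cite{ma}
constructed such tensors on orthogonal modular varieties. Nadel
\cite{na} and Brunebarbe \cite{br} obtained hyperbolicity at high level
from modular forms which vanish to high order at infinity.

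In this paper we allow dominant maps of any degree and any fibre
dimension. We show that there is no dominant rational map
$\A_g\rat\A_h$ for $g>h\geq45$, and that there is none for all but
finitely many pairs $g>h\geq7$ (Theorem~\ref{siegel} and
Corollary~\ref{ag}). For large $e$ we determine all dominant rational
maps to $\F_{2e}$ from irreducible locally symmetric varieties of
higher rank (Theorems~\ref{k3} and~\ref{list}). In both cases we use a
modular form on the target to cancel the poles caused by local
monodromy, whether of finite or of infinite order. After that, Mok's
method of integrating along directions of zero bisectional curvature
can be applied on the source.

\section{Basic results on locally symmetric varieties}

All varieties are complex. Let $\Omega$ be a bounded symmetric domain
of rank $r\geq2$ with base point $o$, and let $G$ be the identity
component of its automorphism group. Let $\Gamma<G$ be an irreducible
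lattice, possibly with torsion. Then $X=\Gamma\backslash\Omega$ is a
quasi-projective variety. We refer to \cite{mok} for standard facts
about these domains.

By the polydisc theorem, $\Omega$ contains a polydisc $\Delta^r$
centred at $o$ on which $SU(1,1)^r$ acts through $G$, and every
tangent vector is a $G$-translate of a vector tangent to $\Delta^r$ at
$o$. The number of nonzero coordinates is the \emph{rank} of the
vector. Order the factors in any way and let $S<G$ be the image of the
last copy of $SU(1,1)$.

The first lemma is the usual Ahlfors--Schwarz lemma for volume forms.

\begin{lemma}\label{ahlfors}
Let $\rho\geq0$ be continuous on the unit ball of $\C^q$ and let
$c>0$. Suppose that, where $\rho>0$, the function $\log\rho$ is smooth
and plurisubharmonic and
$\det(\partial_i\bar\partial_j\log\rho)\geq c\rho$. Then
$\rho(0)\leq(q+1)^q/c$.
\end{lemma}

\begin{proof}
By exhausting the ball we may assume that $\rho$ is bounded, and also
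that $\rho(0)>0$. The function $\rho\,(1-|z|^2)^{q+1}$ has an interior
maximum. There the complex Hessian of $\log\rho$ is at most that of
$-(q+1)\log(1-|z|^2)$, whose determinant is
$(q+1)^q(1-|z|^2)^{-q-1}$. So the maximum is at most $(q+1)^q/c$.
\end{proof}

The second is the form of Mok's argument that we need.

\begin{lemma}\label{ergodic}
Let $u\geq0$ be a bounded continuous function on $\Gamma\backslash G$.
Suppose that, for each $x\in G$, the value $u(xs)$, $s\in S$, depends
only on $s\cdot0\in\Delta$ and is a subharmonic function of this
point. Then $u$ is constant.
\end{lemma}

\begin{proof}
Fix $s\in S$ and let $Pu(x)$ be the average of $u(xks)$ over the
rotations $k\in S$ about $0$. Then $u\leq Pu$. The two functions have
the same integral over $\Gamma\backslash G$, so they are equal. The
same applies to $u^2$. Thus $P(u^2)=(Pu)^2$, which forces
$u(xs)=u(x)$. Since $S$ is closed and noncompact and $\Gamma$ is
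irreducible, $u$ is constant by Moore's ergodicity theorem \cite{mo}.
\end{proof}

Our targets are quotients $Y=\Lambda\backslash\D$ of two kinds. In the
first, $\D$ is the Siegel space $\HH_h$ and $\Lambda=Sp(2h,\Z)$. A
modular form $F$ of weight $k$ then has the invariant norm
$\|F\|^2=|F|^2(\det\Im\tau)^k$. In the second, $L$ is a lattice of
signature $(2,n)$, the domain $\D$ is one of the two components of
\[
 \{[\omega]\in\mathbb P(L\otimes\C):(\omega,\omega)=0,\
 (\omega,\bar\omega)>0\},
\]
and $\Lambda$ has finite index in the group $O^+(L)$ of isometries
preserving $\D$. A modular form of weight $k$ is then an invariant
holomorphic function of $\omega$, homogeneous of degree $-k$, and
$\|F\|^2=|F|^2(\omega,\bar\omega)^k$. In both cases there is an
invariant K\"ahler form $\theta$ on $\D$ such that
\begin{equation}\label{lelong}
 \dd\log\|F\|^2=-k\theta
\end{equation}
away from the zeros of $F$. We measure tangent vectors of $\D$ and
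their exterior products with $\theta$.

\begin{lemma}\label{lift}
Let $f:X\rat Y$ be a dominant rational map. There is a
$\Gamma$-invariant hypersurface $R\subset\Omega$, possibly empty, such
that $f$ has local holomorphic lifts to $\D$ on $\Omega\setminus R$,
unique up to $\Lambda$, and their monodromy around each component of
$R$ is different from $\pm1$.
\end{lemma}

\begin{proof}
Outside a proper $\Gamma$-invariant analytic set $A$, the map
$\Omega\rat Y$ is holomorphic and avoids the branch locus of
$\D\to Y$. Let $R$ be the union of the codimension one components of
$A$ with nontrivial monodromy. If $B$ is a ball disjoint from $R$, then
$\pi_1(B\setminus A)$ is normally generated by meridians, so a lift is
single valued on $B\setminus A$. Realize $\D$ as a bounded convex
domain. The lift extends over $B$ by Riemann's theorem, and its values
lie in $\D$ by the maximum principle.
\end{proof}

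We write $f$ for these local lifts as well.

\section{Rational maps between Siegel modular varieties}

In this section $\Omega=\HH_g$ with $g\geq2$. We take $S$ to be the
group which acts on the block diagonal matrices
$\HH_{g-1}\times\HH_1$ through the second factor. Each tangent space
of $\HH_g$ has the form $\Sym^2V$ with $\dim V=g$. The $G$-translates
of $T_o\HH_{g-1}$ in it are the subspaces $\Sym^2V'$, where $V'$ runs
over all hyperplanes of $V$.

\begin{lemma}\label{quadrics}
Let $c\geq1$ and let $W\subset\Sym^2V^*$ be a subspace such that
$\dim(W\cap\ell V^*)\geq c$ for every nonzero $\ell\in V^*$. Then
$\dim W\geq cg-c(c-1)/2$.
\end{lemma}

\begin{proof}
The subspaces of a given dimension with this property form a closed
$GL(V)$-invariant subset of a Grassmannian. By Borel's fixed point
theorem we may assume that $W$ is invariant under the triangular
group. Then $W$ is spanned by a set of monomials $x_ix_j$ which is
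closed under lowering indices. Taking $\ell=x_g$, we find that
$x_ix_g\in W$ for some $i\geq c$. Hence $W$ contains all $x_ix_j$ with
$i\leq c$ and $i\leq j\leq g$, and there are $cg-c(c-1)/2$ of these.
\end{proof}

In the next lemma $Z$ is either $\A_h$, or a smooth projective variety
with a K\"ahler form $\theta$. In the first case ``holomorphic'' means
that $f$ has a local holomorphic lift to $\HH_h$.

\begin{lemma}\label{criterion}
Let $f:\Gamma\backslash\HH_g\rat Z$ be dominant and let
$1\leq q\leq p=\dim Z$. Suppose that $\Phi\geq0$ is a continuous
$\Gamma$-invariant function on the decomposable tangent $q$-vectors of
$\HH_g$, and that there are $C,\varepsilon>0$ with the following
properties.
\begin{itemize}
\item[$(a)$] Over a dense open set, $\Phi(\xi)>0$ whenever
$f_*\xi\neq0$.
\item[$(b)$] Wherever $\Phi>0$, the map $f$ is holomorphic, $\Phi$ is
smooth, $\Phi(\xi)\leq C\|f_*\xi\|^2$, and
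$\dd\log\Phi\geq\varepsilon f^*\theta$ along every holomorphic family
of decomposable $q$-vectors.
\end{itemize}
Then $p\geq cg-c(c-1)/2$, where $c=p-q+1$.
\end{lemma}

\begin{proof}
Let $\xi$ be a decomposable $q$-vector tangent to $\HH_{g-1}$ at $o$.
After scaling $\xi$, there is a holomorphic map $\varphi$ from the unit
ball of $\C^q$ to $\HH_g$ which sends
$\partial=\partial_1\wedge\dots\wedge\partial_q$ at the origin to
$\xi$. By $(b)$, for every $x\in G$ the function
$\rho=\Phi(x\varphi_*\partial)$ satisfies the hypothesis of
Lemma~\ref{ahlfors} with the constant $\varepsilon^q/C$. So
$u(x)=\Phi(x\xi)$ is bounded.

The $q$-vectors $s\xi$, $s\in S$, form a holomorphic family over the
disc $S\cdot o$, since $S$ acts trivially on the factor $\HH_{g-1}$.
By $(b)$ and Lemma~\ref{ergodic}, $u$ is constant. If it were positive,
then $(b)$ would show that $f^*\theta$ vanishes on every disc
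$xS\cdot o$. The tangent vectors of these discs span every tangent
space, so $f$ would be constant. Therefore $u=0$.

Choose a point where $(a)$ holds and $f$ is a submersion. We have shown
that $df$ has rank less than $q$ on every $\Sym^2V'$ at this point.
Let $W\subset\Sym^2V^*$ be the image of the transpose of $df$. It has
dimension $p$. If $V'=\ker\ell$, then $W\cap\ell V^*$ is the kernel of
restriction to $\Sym^2V'$, and so has dimension at least $p-q+1$. Now
apply Lemma~\ref{quadrics}.
\end{proof}

To construct $\Phi$ for the target $\A_h$ we need an estimate of
Reid--Tai type \cite{tai} which survives the deletion of several
eigenvalues. The use of volume elements of small codimension on $\A_h$
goes back to Weissauer \cite{we}. Braces denote fractional parts.

\begin{lemma}\label{age}
Let $a_1,\dots,a_h\in\Q/\Z$. Suppose that the $2h$ numbers
$\exp(\pm2\pi ia_j)$ are the eigenvalues of an integer matrix, and that
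they are neither all $1$ nor all $-1$. Then $\{a_i+a_j\}\geq1/6$ for at
least $h-1$ pairs $i\leq j$.
\end{lemma}

\begin{proof}
Join $i$ to $j$ when $\{a_i+a_j\}\geq1/6$. If this graph is connected,
we are done. Otherwise there is a partition of the indices into
nonempty sets $I,J$ with $\{a_i+a_j\}<1/6$ for $i\in I$ and $j\in J$.
The points $a_i$ $(i\in I)$ and $-a_j$ $(j\in J)$ of $\R/\Z$ are then at
distance less than $1/6$ from each other. So the distances $|a_j|$ from
$0$ differ from each other by less than $1/6$.

Suppose that some $a_j$ has order $n\notin\{1,2,3,4,6\}$. Let $v$ be
$(n-1)/2$, $n/2-1$ or $n/2-2$, according as $n$ is odd, is divisible by
$4$, or is twice an odd number. Then $v$ is prime to $n$, so by Galois
conjugation both $1/n$ and $v/n$ occur among the $|a_j|$. This is
impossible, because $(v-1)/n\geq1/5$.

Thus every $|a_j|$ is one of $0,\frac16,\frac14,\frac13,\frac12$. If
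$0$ or $\frac12$ occurs, then it is the only value, contrary to the
hypothesis. Hence $\{2a_j\}\geq1/3$ for all $h$ indices $j$.
\end{proof}

Let $\chi$ be the product of the even theta constants
\[
 \vartheta_{a,b}(\tau)=\sum_{y\in\Z^h+a/2}
 \exp(\pi i\,y^{T}\tau y+\pi i\,y^{T}b),
 \qquad a,b\in\{0,1\}^h,\quad a^{T}b\ \text{even}.
\]
It is nonzero of weight $k=2^{2h-2}(1+2^{-h})$, and a power of it is a
cusp form for $Sp(2h,\Z)$; see \cite{ig}. In particular $\|\chi\|$ is
invariant and bounded.

\begin{lemma}\label{density}
Let $h\geq9$, $p=h(h+1)/2$ and $q=p-(h-9)$. Let
$f:\Gamma\backslash\HH_g\rat\A_h$ be dominant. Put $\Phi=0$ over $R$
and
\[
 \Phi(\xi)=\|\chi\circ f\|^{17/k}\,\|f_*\xi\|^2
\]
elsewhere. Then $\Phi$ satisfies the hypotheses of
Lemma~$\ref{criterion}$.
\end{lemma}

\begin{proof}
Only the curvature inequality and continuity along $R$ need proof.

Up to a constant factor in the metric, the tangent bundle of $\HH_h$
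is the symmetric square of the trivial bundle $\C^h$ with metric
$(\Im\tau)^{-1}$. Minus the curvature of the latter bundle in a
direction $\zeta$ is a positive semidefinite operator of trace
$\|\zeta\|^2$; at $\tau=iI$ it is $\zeta\bar\zeta/4$. Write this
operator as a nonnegative combination of orthogonal projections of rank
one. Each projection acts on $\Sym^2\C^h$, as a derivation, with the
eigenvalue $2$ once, the eigenvalue $1$ exactly $h-1$ times, and all
other eigenvalues $0$. Its compression to a subspace of codimension
$h-9$ therefore has trace at least $9$. It follows that
$\dd\log\|f_*\xi\|^2\geq9f^*\theta$ along every holomorphic family of
decomposable $q$-vectors with $f_*\xi\neq0$. By \eqref{lelong},
\[
 \dd\log\Phi\geq\bigl(9-\tfrac{17}2\bigr)f^*\theta
 =\tfrac12f^*\theta .
\]

Next let $t=0$ be an equation of $R$ near a smooth point. We claim that
\begin{equation}\label{decay}
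 \Phi(\xi)=O(|t|^{1/10})
\end{equation}
for bounded $\xi$. On a punctured polydisc, $f$ defines a polarized
variation of Hodge structure of weight one. Its monodromy
$\gamma\in Sp(2h,\Z)$, whose sign we may choose, is different from
$\pm1$. We use the monodromy theorem, the nilpotent orbit theorem and
the norm estimates in \cite{sc}. Some power $\gamma^m$ is unipotent. On
the cover $t=s^m$ the Hodge bundle extends to a Lagrangian subbundle $E$
of the canonical extension of the flat bundle. Frames of $E$ and of its
dual have norms bounded by a power of $|\log|t||$. The transpose of $df$
is a homomorphism from $\Sym^2E$ to the logarithmic one-forms.

The generator of the covering group acts on all these objects. Choose a
frame $\epsilon_1,\dots,\epsilon_h$ of $E$ consisting of eigenvectors,
with eigenvalues $\exp(2\pi ia_j)$. The eigenvalues of $\gamma$ are then
$\exp(\pm2\pi ia_j)$. By equivariance, the image of
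$\epsilon_i\epsilon_j$ is $t^{\{a_i+a_j\}}$ times a logarithmic one-form
on the original polydisc. An exterior product of logarithmic forms has
at most a simple pole. So, for every $\eta>0$,
\[
 \|f_*\xi\|^2=O(|t|^{2\alpha-2-\eta}),
\]
where $\alpha$ is the sum of the $q$ smallest of the $p$ numbers
$\{a_i+a_j\}$, $i\leq j$. If neither $\gamma$ nor $-\gamma$ is
unipotent, then by Lemma~\ref{age} at least eight of these $q$ numbers
are at least $1/6$. Then $\alpha\geq4/3$ and \eqref{decay} follows.

Otherwise we may take $\gamma$ to be unipotent. In a suitable integral
symplectic basis the lift is $\tau=B\log t/2\pi i$ plus a holomorphic
matrix, where $B=\operatorname{diag}(B',0)$ and $B'$ is a positive
definite integral matrix of size at least one. Moreover
\[
 \Im\tau\geq\frac1{2\pi}\log\frac{t_0}{|t|}\,B+\delta I
\]
for some $t_0,\delta>0$. If the first entry of $a$ is $1$, then
$y^{T}By\geq1/4$ on $\Z^h+a/2$, and so
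$\vartheta_{a,b}=O(|t|^{1/8})$. There are $2^{2h-2}$ such even
characteristics, and the other theta constants are bounded. The factor
$\det\Im\tau$ grows at most like a power of $|\log|t||$. Since
\[
 \frac{17}k\cdot\frac{2^{2h-2}}8=\frac{17}{8(1+2^{-h})}>2.12,
\]
we get $\|\chi\circ f\|^{17/k}=O(|t|^{2.12})$. Together with
$\alpha\geq0$, this proves \eqref{decay}.

Finally, let $t$ be a reduced equation of $R$ near an arbitrary point,
and let $\xi$ be a coordinate $q$-vector field. The function
$\log\Phi(\xi)-\frac1{10}\log|t|$ is plurisubharmonic off $R$, or
identically $-\infty$. By \eqref{decay} it extends across the smooth
points of $R$. It then extends across the singular points, which have
codimension at least two, and so it is locally bounded above. Thus
\eqref{decay} holds near every point of $R$ for coordinate
$q$-vectors, and by the triangle inequality for all bounded $\xi$.
Hence $\Phi$ is continuous.
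\end{proof}

We can now prove the first main result.

\begin{theorem}\label{siegel}
Let $g\geq2$ and let $X$ be the quotient of $\HH_g$ by any lattice.
\begin{itemize}
\item[$(a)$] If $h\geq9$ and there is a dominant rational map
$X\rat\A_h$, then $(h-8)(g-h)\leq36$.
\item[$(b)$] If there is a dominant rational map from $X$ to a variety
$Z$ of general type and positive dimension, then $\dim Z\geq g$.
\end{itemize}
\end{theorem}

\begin{proof}
For $(a)$, Lemmas~\ref{criterion} and~\ref{density} apply with $c=h-8$.
They give
\[
 c(g-h)\leq\frac{h(h+1)}2-ch+\frac{c(c-1)}2
 =\frac{(h-c)(h-c+1)}2=36 .
\]

For $(b)$, take $Z$ smooth and projective, of dimension $p$. Let
$a_0,\dots,a_n$ be a basis of sections of a very ample divisor $A$, and
let $\theta=\dd\log\sum|a_j|^2$. Choose $m\geq1$ and a nonzero section
$s$ of $mK_Z-A$. The pluricanonical forms $sa_j$ pull back to
holomorphic tensors $\sigma_j$ on $\HH_g$, because $f$ is holomorphic
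outside a set of codimension two. For a decomposable $p$-vector $\xi$
put $\Phi(\xi)=(\sum|\sigma_j(\xi)|^2)^{1/m}$. Where $\Phi>0$, the
$\sigma_j(\xi)$ are homogeneous coordinates for $f$. So $f$ is
holomorphic there and $\dd\log\Phi=f^*\theta/m$. The bound
$\Phi(\xi)\leq C\|f_*\xi\|^2$ follows from compactness of $Z$.
Lemma~\ref{criterion} with $q=p$ gives $p\geq g$.
\end{proof}

\begin{corollary}\label{ag}
There is no dominant rational map $\A_g\rat\A_h$ if $g>h\geq45$. Among
the pairs $g>h\geq7$, at most finitely many admit such a map.
\end{corollary}

\begin{proof}
Use part $(a)$ for $h\geq9$ and part $(b)$ for $h=7,8$.
\end{proof}

\section{Rational maps onto moduli spaces of K3 surfaces}

Let $U$ be the hyperbolic plane, and put
\[
 M=U^{\oplus2}\oplus E_8(-1)^{\oplus2},\qquad
 L_d=M\oplus\Z w,\quad (w,w)=-2d.
\]
Let $\D_d$ be the domain of $L_d$, and let $\Lambda_d<O^+(L_d)$ be the
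subgroup acting trivially on $L_d^\vee/L_d$. The moduli space of
quasi-polarized K3 surfaces of degree $2d$ is the $19$-dimensional
variety $\F_{2d}=\Lambda_d\backslash\D_d$; see \cite{ghs}.

For any orthogonal modular variety $\Lambda\backslash\D$, an
\emph{essential arc} is a holomorphic map $\varphi$ from the upper half
plane to $\D$ such that $\varphi(\tau+1)=\gamma\varphi(\tau)$ for some
$\gamma\in\Lambda$ other than $\pm1$. Put $t=\exp(2\pi i\tau)$. We say
that a modular form $F$ of weight $k>0$ is \emph{$\kappa$-vanishing} if
$\|F\|$ is bounded and
\[
 \|F\circ\varphi\|=O(|t|^{\kappa k})\qquad(t\to0)
\]
for every essential arc. The implied constant may depend on the arc.

We first construct such forms on one larger variety and then restrict
them. Let $L_0=M\oplus\langle-2\rangle^{\oplus6}$, with domain $\D_0$ of
dimension $n=24$, and let $\Lambda_0=O^+(L_0)$. Let $v_0$ be the first
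basis vector of $\langle-2\rangle^{\oplus6}$. For $N$ a power of $2$,
put
\[
 \Lambda(N)=\{\gamma\in\Lambda_0:\gamma v_0\equiv\pm v_0
 \bmod NL_0\},\qquad \delta_N=[\Lambda_0:\Lambda(N)].
\]
The following lemma is an instance of a standard argument of
Furstenberg.

\begin{lemma}\label{fixed}
Each $\gamma\in\Lambda_0$ other than $\pm1$ fixes $o(\delta_N)$ cosets
of $\Lambda(N)$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $\mu$ be the invariant probability measure on the orbit of $v_0$
under the closure of $\Lambda_0$ in $GL(L_0\otimes\Z_2)$. The proportion
of fixed cosets is the measure of $\{v:\gamma v\equiv\pm v\bmod N\}$.
It tends to the measure of $\ker(\gamma-1)\cup\ker(\gamma+1)$. So it is
enough to show that proper subspaces of $L_0\otimes\Q_2$ have measure
zero.

Take a subspace of positive measure and of least dimension. It is
nonzero. Its distinct $\Lambda_0$-translates have equal measure and meet
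in null sets, so there are finitely many of them. By Borel's density
theorem, subgroups of finite index in $\Lambda_0$ act absolutely
irreducibly. Hence the subspace is all of $L_0\otimes\Q_2$.
\end{proof}

\begin{lemma}\label{forms}
For every positive integer $\kappa$ there are $N$ and a nonzero
$\kappa$-vanishing modular form of even weight for $\Lambda(N)$.
\end{lemma}

\begin{proof}
Let $Y^*$ and $Y_N^*$ be the Baily--Borel compactifications \cite{bb}
of the quotients of $\D_0$ by $\Lambda_0$ and $\Lambda(N)$. Choose an
even $k_0$ so large and divisible that the forms of weight $k_0$ are the
sections of a very ample divisor $H$ on $Y^*$, and some nonzero section
$\Psi$ vanishes on the boundary and on the branch locus. We write $H$
also for its pullbacks. Put $T=3\kappa k_0$.

Take a projective resolution $\widetilde Y\to Y^*$, an isomorphism where
$\Psi\neq0$, on which the divisor $\sum m_DD$ of $\Psi$ has simple
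normal crossings. We may arrange that
\begin{equation}\label{corner}
 m_D+m_{D'}>T\quad\text{whenever distinct components $D,D'$ meet.}
\end{equation}
To see this, blow up all the strata in order of increasing dimension.
The components of the new divisor correspond to the old strata. The
multiplicity of each is the sum of the $m_D$ over the components $D$
containing the stratum, and two of them meet only if the strata are
nested. So the least sum in \eqref{corner} increases, and we repeat.

Let $\pi:\widetilde Y_N\to\widetilde Y$ be the normalization in the
function field of $Y_N^*$. It is finite of degree $\delta_N$ and is
unramified where $\Psi\neq0$. Locally each branch of it is a quotient of
a cover obtained by taking roots of the coordinates. Hence
$\pi^{-1}(D)$ is locally irreducible, and its irreducible components are
disjoint.

Let $\gamma_D\in\Lambda_0$ represent the monodromy around $D$. Call a
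component of $\pi^{-1}(D)$ \emph{bad} if its ramification index divides
some $\nu$ with $1\leq\nu\leq T$ and $\gamma_D^\nu\neq\pm1$. Let
$\Sigma_D$ be the part of the Cartier divisor $\pi^*D$ supported on the
bad components. Since $\widetilde Y_N$ is normal,
$\mathcal E_D=\pi_*\OO_{\Sigma_D}$ is a torsion-free sheaf on $D$. Its
rank $b_D$ is the number of sheets fixed by one of the finitely many
elements $\gamma_D^\nu$ just mentioned. By Lemma~\ref{fixed},
$b_D=o(\delta_N)$.

For a section of $jH$ on $\widetilde Y_N$, vanishing on the divisor
$Tj\Sigma_D$ imposes at most
\[
 \sum_{i=0}^{Tj-1}h^0\bigl(D,\mathcal E_D(jH-iD)\bigr)
\]
linear conditions. Choose an ample divisor $A$ on $\widetilde Y$ such
that $A$, $A-H$ and all $A+D$ are base point free. Embed $\mathcal E_D$
in $b_D$ copies of a line bundle $\mathcal L$ on $D$. Each term of the
sum is at most $b_D\,h^0(D,\mathcal L((T+1)jA))$. So for fixed $N$ the
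total number of conditions is at most
\[
 C\Bigl(\sum_Db_D\Bigr)j^n+O(j^{n-1}),
\]
where $C$ does not depend on $N$. On the other hand,
$h^0(\widetilde Y_N,jH)\sim\delta_N(H^n)j^n/n!$, with $H^n>0$ computed
on $Y^*$. Taking first $N$ and then $j$ large, we obtain a nonzero
section $F_1$ of $jH$ which vanishes on every $Tj\Sigma_D$. It descends
to the normal variety $Y_N^*$, so it is a modular form for
$\Lambda(N)$.

Put $F=\Psi^{j+1}F_1$. Its weight $k=(2j+1)k_0$ satisfies
$\kappa k\leq Tj$. For any section $s$ of $H$ on $Y^*$ we have, where
$s\neq0$,
\begin{equation}\label{factor}
 \|F\|=|\Psi/s|^j\;|F_1/s^j|\;\|\Psi s^{2j}\|.
\end{equation}
The last factor is the norm of a cusp form, so it is bounded. By
compactness $\|F\|$ is bounded.

Now let $\varphi$ be an essential arc. We may assume that
$\Psi\circ\varphi\not\equiv0$. By Borel's extension theorem \cite{bo},
the induced map of the punctured $t$-disc extends to a map of the disc
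into $Y_N^*$. It lifts to $\widetilde Y_N$. Choose $s$ nonzero at the
image of $t=0$. The first two factors in \eqref{factor} are bounded near
$t=0$, and it suffices to show that one of them is $O(|t|^{Tj})$.

This is clear if $\Psi/s$ vanishes to order greater than $T$. Otherwise,
by \eqref{corner}, the centre of the disc in $\widetilde Y$ lies on at
most one component $D$. It does lie on one, since the monodromy is not
$\pm1$. The order of contact $\nu$ is at most $T$, and the monodromy is
conjugate to $\pm\gamma_D^\nu$. The lifted disc meets a component of
$\pi^{-1}(D)$ whose ramification index divides $\nu$. This component is
bad, so $F_1/s^j=O(|t|^{Tj})$.
\end{proof}

\begin{lemma}\label{restrict}
For every positive integer $\kappa$ and all sufficiently large $d$,
there is a nonzero $\kappa$-vanishing modular form of even weight for
$\Lambda_d$.
\end{lemma}

\begin{proof}
Take $N$ and $F$ from Lemma~\ref{forms}. Near a point of the cone over
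$\D_0$ which lies in $M\otimes\C$, the last six coordinates $y\in\C^6$
form part of a coordinate system. So $F$ cannot vanish at all the points
where $y$ is real. Hence there is a nonempty open cone
$\mathcal C\subset\R^6$ such that, for each $l\in\mathcal C$, the form
$F$ is not identically zero on the part of $\D_0$ spanned by $M$ and
$l$.

The integer points on the sphere of radius $\sqrt m$ in $\R^5$ become
equidistributed as the integer $m$ tends to infinity \cite{po}. It
follows that for large $d$ there is $l\in\mathcal C\cap\Z^6$ with
$\sum l_i^2=d$ and $N\mid l_1$. Indeed, fix a unit vector
$y\in\mathcal C$ with $|y_1|<1$, let $l_1$ be a multiple of $N$ nearest
to $y_1\sqrt d$, and apply equidistribution with $m=d-l_1^2$. Embed
$L_d$ in $L_0$ by $w\mapsto l$, choosing components so that
$\D_d\subset\D_0$.

Extend $\gamma\in\Lambda_d$ by the identity on $L_d^\perp$. Orthogonal
projection sends $L_0$ into $L_d^\vee$ and sends $v_0$ into
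$NL_d^\vee$. Since $(\gamma-1)L_d^\vee\subset L_d$, the extension
belongs to $\Lambda(N)$. It is different from $\pm1$ if $\gamma$ is.
Thus $F$ restricts to a nonzero modular form for $\Lambda_d$ with the
same weight and norm, and essential arcs for $\Lambda_d$ are essential
for $\Lambda(N)$.
\end{proof}

This brings us to the second main result.

\begin{theorem}\label{k3}
There is an integer $e_0$ with the following property. Let $e\geq e_0$,
let $\Omega$ be a bounded symmetric domain of rank at least two, let
$\Gamma<G$ be an irreducible lattice, and let
$f:\Gamma\backslash\Omega\rat\F_{2e}$ be a dominant rational map. Then
$f$ is induced by an isomorphism $\Omega\to\D_e$ which conjugates
$\Gamma$ into the image of $\Lambda_e$. In particular $f$ is a finite
morphism.
\end{theorem}

\begin{proof}
The holomorphic sectional curvature of $\theta$ is bounded above by a
negative constant. So there is $0<c_0\leq1$, independent of $e$, such
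that $\partial\bar\partial\log\|\varphi'\|^2\geq c_0\|\varphi'\|^2$ for
every immersed holomorphic disc $\varphi$ in $\D_e$. Fix an integer
$\kappa>2/c_0$. Choose $e_0\geq2$ so that Lemma~\ref{restrict} gives a
nonzero $\kappa$-vanishing form $F$ for $\Lambda_e$ whenever $e\geq e_0$.
Let $k$ be its weight.

The quadratic differential $Q=(d\omega,d\omega)$ is multiplied by
$\lambda^2$ when $\omega$ is multiplied by a function $\lambda$. It
defines the conformal structure of $\D_e$, and has rank $19$. Thus
$FQ^{k/2}$ is a $\Lambda_e$-invariant holomorphic symmetric differential
on $\D_e$. Let $\sigma$ be its pullback to $\Omega\setminus R$, with $R$
as in Lemma~\ref{lift}.

We claim that $\sigma$ has bounded norm. Let
$\varphi:\Delta\to\Omega$ be holomorphic with $\varphi(0)\notin R$, and
put
\[
 \rho=\|F\circ f\circ\varphi\|^{c_0/k}\,\|(f\circ\varphi)'\|^2
\]
off the discrete set $\varphi^{-1}(R)$. Let $t$ be a coordinate at a
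point of that set. If the monodromy of $f\circ\varphi$ there is $\pm1$,
then the lift extends holomorphically. If not, the lift is an essential
arc. By the Schwarz lemma $\|(f\circ\varphi)'\|=O(|t|^{-1})$, and so
$\rho=O(|t|^{c_0\kappa-2})$ tends to zero. Hence $\rho$ is continuous on
$\Delta$. Where it is positive, \eqref{lelong} gives
\[
 \partial\bar\partial\log\rho\geq
 \tfrac12c_0\|(f\circ\varphi)'\|^2\geq c\rho ,
\]
with $c>0$ independent of $\varphi$, because $\|F\|$ is bounded. By
Lemma~\ref{ahlfors}, $\rho(0)\leq2/c$. Therefore
\[
 |\sigma(\varphi'(0))|\leq C\,\|F\|\,\|(f\circ\varphi)'(0)\|^k
 =C\,\|F\|^{1-c_0/2}\rho(0)^{k/2}
\]
is bounded independently of $\varphi$. Every tangent vector of
sufficiently small invariant length is the derivative of such a disc, so
the claim follows. By Riemann's theorem $\sigma$ extends to a bounded
$\Gamma$-invariant holomorphic symmetric differential on $\Omega$.

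Let $v$ be tangent to $\Delta^{r-1}\times\{0\}$ at $o$, and put
$\psi(x)=\sigma(xv)$. For $s\in S$, the value $\psi(xs)$ is a holomorphic
function of $s\cdot0$. Lemma~\ref{ergodic}, applied to $|\psi+a|$ for
all $a\in\C$, shows that $\psi$ is constant. But $G$ contains the
rotations which multiply $T_o\Omega$ by a scalar $\lambda$ of modulus
one, and these multiply $\psi$ by $\lambda^k$. So $\psi=0$. The order of
the factors of the polydisc was arbitrary. Consequently, at a general
point of $\Omega$, the quadratic form $b=f^*Q$ has rank $19$ and
vanishes on all tangent vectors of rank less than $r$.

We use the classification of bounded symmetric domains. A quadratic form
which vanishes on two complementary subspaces has even rank. This
excludes reducible $\Omega$. It also excludes the domains of $2\times m$
matrices, where the two rows give such subspaces. Suppose that $\Omega$
is irreducible and $r\geq3$. Its tangent vectors are rectangular,
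symmetric or alternating matrices, or elements of the exceptional Jordan
algebra. In each case the vectors of rank one span, and the sum of two
of them has rank at most two. This gives $b=0$, which is false.

Since $\dim\Omega\geq19$, the only remaining possibility is that
$\Omega$ is the domain of a real quadratic space of signature $(2,m)$.
Its vectors of rank less than two form the null cone of its conformal
structure. So $b$ is proportional to that nondegenerate quadratic form.
Hence $m=19$, and the lifts of $f$ are conformal near a general point.

Identify $\Omega$ with $\D_e$. By the holomorphic Liouville theorem (see
\cite{koc}), a local conformal isomorphism of a smooth quadric of
dimension at least three is the restriction of a projective automorphism
$\alpha$ of the quadric. By analytic continuation, $\alpha$ is a lift of
$f$ on all of the connected set $\Omega\setminus R$. For
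$\gamma\in\Gamma$ the map $\alpha\gamma$ is another lift. So
$\alpha\Gamma\alpha^{-1}$ lies in the image of $\Lambda_e$, and in
particular is real. Then $\alpha^{-1}\bar\alpha$ centralizes $\Gamma$,
and it is trivial by Borel's density theorem. Thus $\alpha$ is real. As
it sends some point of $\D_e$ into $\D_e$, it preserves $\D_e$.
\end{proof}

For example, if $e\geq e_0$, then $\F_{2e}$ is not dominated by any
Siegel or Hilbert modular variety, or by any orthogonal modular variety
of dimension greater than $19$. When the source is another moduli space
of K3 surfaces, the maps can be listed.

\begin{theorem}\label{list}
Let $e\geq e_0$ and $d\geq1$. There is a dominant rational map
$\F_{2d}\rat\F_{2e}$ if and only if $d=em^2$ for some integer $m$. In
that case there are exactly $2^{\nu-1}$ such maps, where $\nu$ is the
number of primes dividing $e$. Each is induced by an isometry of
$M\oplus\Z(w/m)\supset L_d$ onto $L_e$.
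\end{theorem}

\begin{proof}
By Theorem~\ref{k3}, a dominant map is induced by a similarity
$\alpha:L_d\otimes\C\to L_e\otimes\C$ with
$\alpha\Lambda_d\alpha^{-1}\subset\pm\Lambda_e$. By Borel's density
theorem, every conjugate of $\alpha$ under an automorphism of $\C$ is
proportional to $\alpha$. After scaling we may therefore assume that
$\alpha$ is rational. Then $P=\alpha^{-1}(L_e)$ is a
$\Lambda_d$-invariant lattice in $L_d\otimes\Q$.

Call $a\in L_d$ a root if $(a,a)=-2$. The reflection $v\mapsto v+(v,a)a$
lies in $\Lambda_d$, so $(P,a)\,a\subset P$. The roots in $M$ span $M$,
and they are all equivalent under $\Lambda_d$ by Eichler's criterion
\cite{ghs2}. Rescale $\alpha$ so that $(P,a)=\Z$ for these roots. Then
$M\subset P$ and $(P,M)=\Z$. Since $M$ is unimodular,
$P=M\oplus(P\cap\Q w)$.

Let $x,x'$ be isotropic vectors of $U$ with $(x,x')=1$. The root
$a=w+x+(d-1)x'$ satisfies $(x',a)=1$. So $a\in P$, and hence $w\in P$.
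Thus $P=M\oplus\Z(w/m)$ for a positive integer $m$.

The similarity $\alpha$ multiplies the bilinear form by a rational
number $c$, which is positive because of the signature. The rescaled
lattice $M(c)$ is an orthogonal summand of $L_e$, so $c$ is an integer.
The discriminant group of $L_e$ is cyclic, so $c=1$. Hence $\alpha$ is
an isometry of $P$ onto $L_e$, and $d=em^2$.

Conversely, suppose that $d=em^2$ and let $P=M\oplus\Z(w/m)\cong L_e$.
As $L_d\subset P\subset P^\vee\subset L_d^\vee$, the group $\Lambda_d$
preserves $P$ and acts trivially on $P^\vee/P$. So every isometry
$P\to L_e$ which carries $\D_d$ to $\D_e$ induces a finite map. Two of
them induce the same map exactly when they differ by an element of
$\pm\Lambda_e$. The number of maps is therefore
$[O^+(L_e):\pm\Lambda_e]$.

The group $O(L_e)$ maps onto the orthogonal group of the discriminant
form \cite{ni}. So does $O^+(L_e)$, because $-1$ on one copy of $U$ is
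trivial on the discriminant group and exchanges the two components. That
orthogonal group is $\{y\in\Z/2e:y^2\equiv1\bmod4e\}$. It has order
$2^\nu$, and $-1\neq1$ in it. The index is thus $2^{\nu-1}$.
\end{proof}

\section{Concluding remarks}

Our argument gives no explicit value of $e_0$, since it depends on the
resolution chosen in Lemma~\ref{forms}. We do not know whether
Theorem~\ref{k3} holds as soon as $\F_{2e}$ is of general type.
Similarly, Corollary~\ref{ag} leaves finitely many pairs with
$7\leq h\leq44$ undecided, among them all those with $g=h+1$.

Lemmas~\ref{fixed}--\ref{restrict} use no special property of $M$. For
sources of orthogonal type, the proof of Theorem~\ref{k3} therefore
applies to the lattices $M'\oplus\langle-2e\rangle$ with $e$ large,
where $M'$ is any fixed even lattice of signature $(2,n)$ with $n\geq2$.
Higher rank, on the other hand, is essential to the way we use
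Lemma~\ref{ergodic}, and the method says nothing about maps from ball
quotients.

\end{document}
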